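\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\SG}{\mathscr{G}}
\newcommand{\SL}{\mathscr{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FC}{\mathfrak{C}}
\newcommand{\FP}{\mathfrak{P}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\fg}{\hat{\mathfrak{g}}}
\newcommand{\fw}{\mathfrak{w}}
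\newcommand{\mm}{\mathbf{m}}
\DeclareMathOperator{\HO}{\mathbf{H}}
\DeclareMathOperator{\Sym}{\mathbf{Sym}}
\DeclareMathOperator{\UEA}{\mathbf{U}}
\DeclareMathOperator{\Gr}{\mathbf{Gr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}

\title[Affine Yangians and CoHAs of points]{Affine Yangians and the cohomological Hall algebra of points on surfaces and Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cohomological Hall algebra of zero-dimensional sheaves on every smooth quasi-projective Calabi--Yau threefold, and on every smooth quasi-projective surface, with no purity assumption. It is the positive half of an affine Yangian with coefficients in the cohomology of the variety, and in particular it is spherically generated. We also obtain relations at the level of sheaves on symmetric products, and deduce presentations of the equivariant Hall algebras with compact or nilpotent supports.
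\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hall algebras}
Let $X$ be a connected smooth quasi-projective complex variety, and let $\FM_n$ be the stack of coherent sheaves of length $n$ on $X$. If $X$ is a surface, then
\[
\CA_X=\bigoplus_{n\geq 0}\HO^{\mathrm{BM}}(\FM_n,\Q)
\]
carries the cohomological Hall algebra (CoHA) product of \cite{SV,KV}. Davison \cite{Dav22} computed this algebra for $X=\BA^2$. It is generated in length one, it is the enveloping algebra of a degeneration of $W^+_{1+\infty}$, and its torus-equivariant version is the positive half of the affine Yangian of $\mathfrak{gl}_1$.

Mellit, Minets, Schiffmann and Vasserot \cite[Thm.~B]{MMSV} extended this description to surfaces with pure cohomology. Purity excludes, for instance, $X=(\BC^*)^2$, for which $\FM_n$ is the character stack of the two-torus. Versions with support conditions are treated, under further hypotheses, in \cite{MMSV} and \cite[Thm.~6.7]{DPSSV}. Hennecart \cite{Hen} describes the nilpotent CoHAs of $\BA^2$ for tori preserving the symplectic form, and leaves open the case of the full torus. A shuffle algebra approach to loop-nilpotent CoHAs is developed in \cite{JN}.

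\subsection{Donaldson--Thomas theory}
Now let $X$ be a Calabi--Yau threefold, by which we mean a threefold with a nowhere vanishing $3$-form. An orientation of $\FM_n$ determines a perverse sheaf $\varphi_n$, locally a sheaf of vanishing cycles \cite{BBDJS,BBBBJ}. Given \emph{strong orientation data}, Kinjo, Park and Safronov \cite{KPS}, and independently Descombes \cite{Des}, construct an associative product on
\[
\CA_X=\bigoplus_{n\geq 0}\HO(\FM_n,\varphi_n).
\]
By dimensional reduction, \cite{Dav22} computes this algebra for $X=\BA^3$. For general $X$, a description as a deformed $W_{1+\infty}$ algebra is conjectured in the last section of \cite{MMSV}; see also \cite[Conj.~4.4]{Dav26}.

We show in Proposition \ref{orient} that zero-dimensional sheaves always admit strong orientation data for which $\varphi_1$ is constant. Throughout, $\CA_X$ is defined using any such data.

\subsection{Results}
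Let $X$ be either a surface or a Calabi--Yau threefold, and set $d=\dim X$. Let $G$ be a connected linear algebraic group acting on $X$, and preserving the $3$-form if $d=3$. From now on cohomology is $G$-equivariant, and so is $\CA_X$. We write $R=\HO_G(\mathrm{pt})$ and $H=\HO_G(X)$. Let $c_i\in H$ be the Chern classes of $X$, let $\Delta\colon X\to X^2$ be the diagonal, and set
\[
\kappa=\begin{cases}-c_1&d=2\\ 1&d=3,\end{cases}\qquad\quad \sigma_2=c_2-c_1^2,\qquad\quad \sigma_3=\Delta_*\kappa .
\]
For a threefold, then, $\sigma_2=c_2$ and $\sigma_3$ is the class of the diagonal.

Suppose that $H$ is free over $R$, which is no condition if $G$ is trivial. Then $\HO_G(X^r)=H^{\otimes r}$. We define $\CY_X^+$ to be the $R$-algebra with generators $e_i(\lambda)$ for $i\geq 0$, which are $R$-linear in $\lambda\in H$, of length one and of degree $2i-2+|\lambda|$, and with relations
\begin{gather}
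[e_i(\lambda),e_j(\mu)]=[e_i(\lambda\mu),e_j(1)],\tag{Y1}\label{Y1}\\
\begin{split}
\sum_{k=0}^3(-1)^k\binom3k[e_{i+3-k}(\lambda),e_{j+k}(1)]+[e_{i+1}(\sigma_2\lambda),e_j(1)]\qquad\\
-[e_i(\sigma_2\lambda),e_{j+1}(1)]=-(e_ie_j+e_je_i)(\Delta_*(\kappa\lambda)),
\end{split}\tag{Y2}\label{Y2}\\
\sum_{w\in\FS_3}\pm\,[e_{i_{w(1)}}(\lambda_{w(1)}),[e_{i_{w(2)}}(\lambda_{w(2)}),e_{i_{w(3)}+1}(\lambda_{w(3)})]]=0.\tag{Y3}\label{Y3}
\end{gather}
Here $(e_ie_j)(\lambda\otimes\mu)=e_i(\lambda)e_j(\mu)$, and $\pm$ is the Koszul sign. For affine space with its two-dimensional torus these are the relations of the affine Yangian \cite{AS,Tsy}. For surfaces they are, up to conventions, those of \cite{MMSV}.

Let $\mathcal V$ be the tautological rank $n$ bundle on $\FM_n$, and set $u=\ch_1(\mathcal V)$ and $\psi=2\ch_2(\mathcal V)$. The length one part of $\CA_X$ is $H[u][2]$.

\begin{thmx}[Theorem \ref{main}]\label{ThmA}
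Let $X$ be any surface or Calabi--Yau threefold, with $H$ free over $R$. Then $e_i(\lambda)\mapsto u^i\lambda$ defines an isomorphism of algebras $\CY^+_X\cong\CA_X$. In particular, $\CA_X$ is spherically generated.
\end{thmx}

For threefolds this supplies the conjectured description, and for surfaces it removes the purity hypothesis.

We will construct classes $\alpha_n(\lambda)\in\CA_X$ of length $n$, analogous to Nakajima operators. The classes $u^k\alpha_n(\lambda)$ span a copy of
\[
\fg_X=\bigoplus_{n\geq1}H[u][2],
\]
the affinized BPS cohomology. For $\BA^2$ this is the affine BPS Lie algebra of \cite{Dav22}. In general it need not be a Lie subalgebra.

\begin{thmx}[Corollary \ref{envelope}]
Let $H$ be free over $R$. Then $\fg_X\subset\CA_X$ is closed under the commutator if and only if $\sigma_3=0$. In that case it is the form $\fw_X$ of $W^+_{1+\infty}$ defined in \S\ref{wsec}, and $\CA_X\cong\UEA_R(\fw_X)$.
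\end{thmx}

Theorem \ref{ThmA} is false without freeness, and so is its analogue with supports: spherical generation fails (Remark \ref{sharp}). Our next result needs no such hypothesis. The algebra $\CA_X$ is the cohomology of an algebra object $\SA=(\SA_n)$ in complexes of sheaves on the symmetric products $X^{(n)}$. Let $i_n\colon X\to X^{(n)}$ be the small diagonal.

\begin{thmx}[Proposition \ref{alpha}, Theorems \ref{PBW} and \ref{cutjoin}]\label{ThmC}
For all $X$ and $G$ there are canonical morphisms $\alpha_n\colon i_{n*}\Q_X[2]\to\SA_n$, inducing an isomorphism of complexes
\[
\Sym\Big(\bigoplus_{n\geq1}i_{n*}\Q_X[2]\otimes\Q[u]\Big)\cong\SA .
\]
The following identities hold, and they lift to identities between morphisms of complexes:
\begin{gather}
[\alpha_a(\lambda),\alpha_b(\mu)]=0,\qquad [u\alpha_a(\lambda),\alpha_b(\mu)]=-ab\,\alpha_{a+b}(\lambda\mu),\label{R1}\\
\psi\alpha_n(\lambda)=\frac1n u^2\alpha_n(\lambda)-\frac{n^3-n}{12}\alpha_n(\sigma_2\lambda)+\frac12\sum_{a+b=n}ab\,(\alpha_a\alpha_b)(\Delta_*(\kappa\lambda)).\label{R2}
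\end{gather}
\end{thmx}

Let $I$ be the cohomology of $X$ with supports in a closed invariant subvariety $Z$, or with compact supports. Taking cohomology of $\SA_n$ with supports in $Z^{(n)}$, or with compact supports, gives a Hall algebra $\CA_{X,I}$.

\begin{thmx}[Theorem \ref{supports}]\label{ThmD}
Let $I$ be free over $R$. As an $R$-algebra with two commuting $R$-linear derivations $u$ and $\psi$, the algebra $\CA_{X,I}$ is presented by generators $\alpha_n(\lambda)$ for $n\geq1$, $R$-linear in $\lambda\in I$, and the relations \eqref{R1} and \eqref{R2}.
\end{thmx}

For $X=\BA^2$, $G=(\BC^*)^2$, and $Z$ an axis or the origin, this presents the two algebras left open in \cite{Hen}.

As in \cite{Dav22,MMSV}, the isomorphisms come from a PBW theorem and a dimension count. As in \cite{KV}, we pass from affine space to $X$ by factorization. However, we use neither a faithful representation nor a shuffle algebra. Instead we restrict to the open substack of curvilinear sheaves, which is smooth even on a threefold, and on which the Hall product is an ordinary pushforward. There \eqref{Y2} becomes the relation in the cohomology of a blow-up (compare \cite[Appendix]{Keel}). For surfaces, the second identity in \eqref{R1} is a form of Lehn's formula \cite{Lehn}, and the use of curvilinear subschemes to compute such constants is familiar from \cite{ES,Lehn}.

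\subsection{Notation and conventions}
\begin{itemize}
\item Coefficients are rational, commutators are supercommutators, and tensor products of $R$-modules are over $R$.
\item The first factor in a Hall product is the subsheaf. The other convention changes the sign of $\kappa$, which is undone by $e_i\mapsto(-1)^ie_i$.
\item For positive integers $a_1,\dots,a_r$ with sum $n$, the finite map $i_{a_1,\dots,a_r}\colon X^r\to X^{(n)}$ sends $(p_j)$ to $\sum a_jp_j$.
\item For a connected group, forgetting equivariance is fully faithful on perverse sheaves. We use this repeatedly.
\end{itemize}

\section{Algebraic background}
In this section $H$ is free over $R$. We write $E_1(s,\lambda)=\sum_i e_i(\lambda)s^i/i!$. The generating series of the left hand side of \eqref{Y2} is
\[
(\partial_s-\partial_t)^3[E_1(s,\lambda),E_1(t,1)]+(\partial_s-\partial_t)[E_1(s,\sigma_2\lambda),E_1(t,1)].
\]

\subsection{The Lie algebra $\fw_X$}\label{wsec}
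Let $\fw_X$ be the free $H$-module on symbols $z^nD^k$, of length $n\geq1$ and degree $2k-2$ for $k\geq0$, with bracket
\[
[z^ae^{sD}\lambda,z^be^{tD}\mu]=\frac2\hbar\sinh\Big(\frac{\hbar(bs-at)}2\Big)z^{a+b}e^{(s+t)D}\lambda\mu,\qquad\hbar^2=-\sigma_2 .
\]
Only even powers of $\hbar$ occur. This is the Moyal bracket of differential operators on $\BC^*$, so it satisfies the Jacobi identity.

\begin{lemma}\label{wlem}
If $\sigma_3=0$, then $e_i(\lambda)\mapsto zD^i\lambda$ defines a surjection $\CY_X^+\to\UEA_R(\fw_X)$. The elements $zD^i\lambda$ generate $\fw_X$.
\end{lemma}
\begin{proof}
Relation \eqref{Y1} is clear. Relation \eqref{Y2} holds because $\Delta_*(\kappa\lambda)=\sigma_3\cdot(\lambda\otimes1)=0$ and $(\partial_s-\partial_t)^2$ acts on $[ze^{sD},ze^{tD}]$ by $\hbar^2$. The left hand side of \eqref{Y3} is a multiple of the cyclic sum of
\[
\tfrac2\hbar\cosh\tfrac{\hbar(s_2-s_3)}2\sinh\tfrac{\hbar(2s_1-s_2-s_3)}2=\tfrac1\hbar\big(\sinh\hbar(s_1-s_2)+\sinh\hbar(s_1-s_3)\big),
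\]
which is zero. Finally, $[zD^{k+1}\lambda,z^n]=n(k+1)z^{n+1}D^k\lambda$ modulo lower powers of $D$.
\end{proof}

\subsection{An upper bound for $\CY_X^+$}
For projective surfaces the next proposition corresponds to \cite[Thm.~A(b)]{MMSV}. The proof below applies to any coefficient ring.

\begin{proposition}\label{bound}
In each length and degree, $\dim\CY_X^+\leq\dim\Sym_R(\fg_X)<\infty$.
\end{proposition}
\begin{proof}
Filter $\CY^+_X$ by giving $e_i(\lambda)$ weight $i$. The associated graded algebra is a quotient of $\UEA_R(\mathcal L)$, where $\mathcal L$ is the Lie superalgebra defined by \eqref{Y1}--\eqref{Y3} with $\sigma_2$ and $\kappa$ replaced by zero. It suffices to find series $E_n(s,\lambda)\in\mathcal L[[s]]$, $R$-linear in $\lambda$, such that
\begin{equation}\label{witt}
[E_a(s,\lambda),E_b(t,\mu)]=(bs-at)E_{a+b}(s+t,\lambda\mu).
\end{equation}
Indeed, their coefficients then span $\mathcal L$, and exhibit it as a graded quotient of $\fg_X$.

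We use induction on $n=a+b$. By \eqref{Y1}, the series $[E_1(s,\lambda),E_1(t,\mu)]$ depends only on $\lambda\mu$, and so is antisymmetric in $s,t$. By \eqref{Y2} it has degree at most two in $s-t$, when written in terms of $s-t$ and $s+t$. This settles $n=2$.

Let $n\geq3$. For a new variable $w$, set $\tilde E_a(s,\lambda)=E_a(s+aw,\lambda)$. These series again satisfy \eqref{witt} for $a+b<n$. Define
\[
f(s;\lambda,\mu)=[\tilde E_1(s,\lambda),\tilde E_{n-1}(-s,\mu)],\qquad g(s;\lambda,\mu)=[\tilde E_2(s,\lambda),\tilde E_{n-2}(-s,\mu)].
\]
The Jacobi identity for $\tilde E_1(s,\lambda)$, $\tilde E_1(t,1)$, $\tilde E_{n-2}(-s-t,\mu)$ reads
\[
(s-t)g(s+t;\lambda,\mu)=(s+(n-1)t)f(s;\lambda,\mu)-((n-1)s+t)f(t;1,\lambda\mu).
\]
Setting $t=s$ shows that $f$ depends only on $\lambda\mu$. Hence so does $g$, and we drop this argument. Setting $t=0$ gives $g(s)=f(s)-(n-1)f(0)$.

If $n\geq4$, then $\tilde E_1(s,\lambda)$ and $\tilde E_2(2s,1)$ commute. Their Jacobi identity with $\tilde E_{n-3}(-3s,1)$ is $2nsf(s)=nsg(2s)$, so
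\[
2f(s)=f(2s)-(n-1)f(0).
\]
If $n=3$, we use $[E_1(s,1),E_1'(t,1)]+[E_1(t,1),E_1'(s,1)]=-2E_2(s+t,1)$. Relation \eqref{Y3} then says that $f(s_1)+f(s_2)+f(s_3)=0$ whenever $s_1+s_2+s_3=0$, so
\[
2f(s)+f(-2s)=0.
\]
In both cases, comparing coefficients shows that $f(s)$ is $s$ times a series in $w$. Writing this series as $nE_n(nw,\lambda\mu)$ defines $E_n$ and proves \eqref{witt} for $a=1$.

For $a>1$, the Jacobi identity for $E_1(s,\lambda)$, $E_{a-1}(t,1)$, $E_b(v,\mu)$ expresses
\[
((a-1)s-t)[E_a(s+t,\lambda),E_b(v,\mu)]
\]
through brackets that are known by induction on $a$. Since the formula \eqref{witt} itself satisfies the Jacobi identity, the result is the one predicted by \eqref{witt}. Now cancel the linear factor.
\end{proof}

\section{DT theory background}

\subsection{Moduli stacks and curvilinear sheaves}\label{curv}
Let $\pi\colon\FM_n\to X^{(n)}$ be the support map. For $n=a+b$, let $\FM_{a,b}$ be the stack of pairs $F'\subset F$ of lengths $a$ and $n$. We have the correspondence
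\[
\FM_a\times\FM_b\xleftarrow{\ \gr\ }\FM_{a,b}\xrightarrow{\ \ev\ }\FM_n,
\]
where $\gr$ records $(F',F/F')$ and the proper map $\ev$ records $F$.

A sheaf is \emph{curvilinear} if it is the structure sheaf of a subscheme whose local rings all have the form $\BC[z]/z^k$. Such sheaves form an open substack $\FC_n\subset\FM_n$, and their subsheaves and quotients are curvilinear. Set $\FC_{a,b}=\ev^{-1}(\FC_n)$. Let $\FP_n\subset\FC_n$ be the reduced locus of sheaves supported at one point, and let $\FP_{a,b}\subset\FC_{a,b}$ be the preimage of $\FP_a\times\FP_b$.

Analytically locally on $X^{(n)}$ we may take $X=\BA^d$. A curvilinear sheaf is then cyclic over $\BC[z]$ for a general linear coordinate $z$. The stack of sheaves cyclic over $\BC[z]$ has a smooth atlas of relative dimension $n$, namely the affine space of pairs $(P,Q)$, where $P$ is a monic polynomial of degree $n$ and $Q$ is a $(d-1)$-tuple of polynomials of degree less than $n$. In this chart:
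\begin{itemize}
\item $\FC_{a,b}$ is the space of triples $(P',P'',Q)$, with $P',P''$ monic of degrees $a,b$, and $\ev$ is given by $P=P'P''$;
\item $\FP_n$ is given by $P=(z-v)^n$;
\item $\FP_{a,b}$ is given by $P'=(z-v)^a$ and $P''=(z-w)^b$.
\end{itemize}
We read off the following facts. All four stacks are smooth. The stacks $\FC_n$ and $\FC_{a,b}$ have dimension $(d-1)n$, and $\ev$ is finite and flat between them, with one-point fibres over $\FP_n$. The map $\gr$ is transverse to $\FP_a\times\FP_b$. The stack $\FP_{a,b}$ is the reduced fibre product of $\pi\colon\FC_n\to X^{(n)}$ and $i_{a,b}$. In particular $\FP_{a,b}=\FP_{b,a}$, and it contains $\FP_n$ as the divisor $v=w$.

All four stacks are also connected. The fibres of $\FP_n\to X$ are dominated by spaces of jets of smooth arcs. In the other three cases, the locus where the roots of $P$ (respectively $v$ and $w$) are distinct is dense and connected.

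\subsection{Relative Hall algebras}
Addition of cycles $\oplus\colon X^{(a)}\times X^{(b)}\to X^{(a+b)}$ is finite. It defines a symmetric monoidal product $\oplus_*(-\boxtimes-)$ on sequences of bounded below complexes on the $X^{(n)}$. Set
\[
\SG_n=\bigoplus_{k\geq0}i_{n*}\Q_X[2-2k],\qquad\SG=(\SG_n)_{n\geq1}.
\]

Suppose we are given $G$-equivariant constructible complexes $\CF_n$ on $\FM_n$, and an associative system of morphisms $\zeta_{a,b}\colon\gr^*(\CF_a\boxtimes\CF_b)\to\ev^!\CF_{a+b}$. Set $\SA_n=\pi_*\CF_n$ and $\SA_0=\Q$. Pullback along $\gr$, followed by $\zeta_{a,b}$ and the counit $\ev_*\ev^!\to\mathrm{id}$, makes $\SA$ an algebra object. We call $(\CF,\zeta)$ \emph{Hall data} if the following hold.
\begin{itemize}
\item[(H1)] $\CF_1=\Q[2]$, and $\CF_n|_{\FC_n}=\SL_n[2n]$ for a local system $\SL_n$ of rank one.
\item[(H2)] $\zeta_{a,b}$ is invertible over the locus of pairs with disjoint supports.
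\item[(H3)] Fix $n$ and forget the $G$-action. Every point of $X$ lies in a coordinate ball $B$ such that over $B^{(n)}$ there is an isomorphism $\Sym(\SG)_n\cong\SA_n$, whose restriction to $\SG_n$ has components $u^k\gamma$ for some $\gamma\colon i_{n*}\Q[2]\to\SA_n$.
\end{itemize}
Over pairs of disjoint cycles, $\gr$ is an isomorphism, $\oplus$ is \'etale, and $\ev$ is the base change of $\oplus$. So by (H2) the product induces an isomorphism
\begin{equation}\label{fact}
\SA_a\boxtimes\SA_b\cong\oplus^!\SA_{a+b}\qquad\text{over pairs of disjoint cycles.}
\end{equation}

\begin{lemma}\label{normal}
Assume \textup{(H1)} and \textup{(H2)}. There are unique trivialisations of the $\SL_n$, extending that of $\SL_1$, in which every $\zeta_{a,b}|_{\FC_{a,b}}$ is the identity. Thus on curvilinear sheaves the Hall product is $\ev_*\gr^*$ in ordinary cohomology.
\end{lemma}
\begin{proof}
On $\FC_{a,b}$ we have $\ev^!\SL_n=\ev^*\SL_n$. So $\zeta_{a,b}$ is a morphism of rank one local systems on a connected stack, and is invertible by (H2). By induction, $\zeta_{1,n-1}$ gives a nowhere vanishing section of $\ev^*\SL_n$. Its trace is a section of $\SL_n$, which is nonzero on $\FP_n$ because there the fibres are points. Hence $\SL_n$ is trivial, and we normalise by $\zeta_{1,n-1}=1$. Associativity gives $\zeta_{1,a-1}\zeta_{a,b}=\zeta_{a-1,b}\zeta_{1,n-1}$, so all of the constants $\zeta_{a,b}$ equal $1$.
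\end{proof}

\subsection{Affine space and surfaces}\label{affine}
The critical locus of $W=\mathrm{Tr}(A_1[A_2,A_3])$ on $\mathfrak{gl}_n^3$ is the commuting scheme, so the vanishing cycles of $W$ form a perverse sheaf $\phi_n$ on $\FM_n(\BA^3)$. The relative PBW theorem \cite[Thm.~C]{DM} gives
\[
(\pi_*\phi_n)_n\cong\Sym\Big(\bigoplus_{n\geq1}\mathcal{BPS}_n[-1]\otimes\Q[u]\Big),
\]
where the generators are embedded by means of the action of $u$. By \cite[Thm.~5.1]{Dav23}, $\mathcal{BPS}_n=i_{n*}\Q[3]$. So the sheaves $\phi_n$ satisfy (H3). Pushing forward to $(\BA^2)^{(n)}$ and applying dimensional reduction \cite[Thm.~A.1]{Dav17} shows that the dualising complexes of the stacks $\FM_n(\BA^2)$ satisfy (H3) as well; see \cite[Thm.~D]{Dav23}.

For a surface $X$, let $\CF_n$ be the dualising complex. The derived enhancement of $\gr$ is quasi-smooth of relative dimension zero, and is an isomorphism over disjoint pairs. Its purity transformation $\gr^*\to\gr^!$ \cite{Khan} provides the associative system $\zeta_{a,b}$ that defines the CoHA; see \cite{DHS}. Conditions (H1) and (H2) are clear, and (H3) is analytically local. So these are Hall data.

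\subsection{Threefolds}
Let $d=3$. The $3$-form gives $\FM_n$ a $(-1)$-shifted symplectic enhancement \cite{BD}, and hence a d-critical structure \cite{BBBBJ}. An orientation $o_n$ is a square root of $\det\mathrm{RHom}(\mathcal E,\mathcal E)$ on the reduced stack, where $\mathcal E$ is the universal sheaf. Twisting $o_n$ by a $\mu_2$-torsor twists $\varphi_n$ by the associated local system. On the smooth stack $\FC_n$ we have $\varphi_n=\SL_n[2n]$, with $\SL_n$ associated to a $\mu_2$-torsor.

We use \cite[Thms.~A and B]{KPS} in the following form. The orientation $o_{a+b}$ induces an orientation $o_{a,b}$ of $\FM_a\times\FM_b$, whose DT sheaf is naturally isomorphic to $\gr_*\ev^!\varphi_{a+b}$. An isomorphism $o_a\boxtimes o_b\cong o_{a,b}$ therefore gives an isomorphism
\begin{equation}\label{integral}
\varphi_a\boxtimes\varphi_b\cong\gr_*\ev^!\varphi_{a+b},
\end{equation}
whose adjoint is $\zeta_{a,b}$. These morphisms are associative up to the sign by which the chosen isomorphisms of orientations fail to be associative. The choices form strong orientation data if this sign is always $1$.

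\begin{proposition}\label{orient}
There are strong orientation data with $\varphi_1$ constant. For any such data, the sheaves $\varphi_n$ and the isomorphisms \eqref{integral} are $G$-equivariant.
\end{proposition}
\begin{proof}
Commuting triples with joint spectrum in a ball form a star-shaped space, and $\GL_m$ is connected. So $X^{(n)}$ has a basis of open sets whose preimages in $\FM_n$ are connected and simply connected. Hence $\FM_n$ is connected, and $\mu_2$-torsors on $\FM_n$ descend to $X^{(n)}$. As $X^{(n)}$ is normal, such a torsor is trivial once it is trivial over a dense Zariski open subset of $X^{(n)}$. The same applies to $\FM_a\times\FM_b$ and $G\times\FM_n$.

The variety $X^{(n)}$ is the good moduli space of $\FM_n^{\mathrm{red}}$. The automorphism group of a semisimple sheaf acts on its self-extensions through adjoint representations, which have trivial determinant. So $\det\mathrm{RHom}(\mathcal E,\mathcal E)$ descends to $X^{(n)}$, by \cite[Thm.~10.3]{Alp}. For $n=1$ it is a power of the canonical bundle, hence trivial. Its pullback to $X^n$ thus has a product trivialisation away from the diagonals, and this extends across them. The group $\FS_n$ acts on this trivialisation by a character, which is trivial because $\FS_n$ has fixed points. So the bundle is trivial, and orientations $o_n$ exist.

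Over reduced cycles, $\SL_n$ descends to the configuration space. The local fundamental groups of the configuration space inside $X^{(n)}$ are products of symmetric groups. They are generated by small loops around the divisor of nonreduced subschemes in $\FC_n$, on which $\SL_n$ has trivial monodromy. So the descended local system extends to $X^{(n)}$. After twisting $o_n$ by it, we may fix trivialisations of all the $\SL_n$.

The orientations $o_a\boxtimes o_b$ and $o_{a,b}$ now both have constant DT sheaves over reduced cycles. So the torsor of isomorphisms between them is trivial. Of its two sections, choose the one for which $\zeta_{a,b}|_{\FC_{a,b}}$ is a positive constant. The sign measuring the failure of associativity is constant on the connected stack $\FM_a\times\FM_b\times\FM_c$, and is positive over reduced cycles. This proves the first statement.

Since $G$ preserves the d-critical structure, the pullbacks of $\varphi_n$ along the action and the projection $G\times\FM_n\to\FM_n$ differ by a $\mu_2$-torsor. By the nonequivariant case of Lemma \ref{normal}, this torsor is trivial on $G\times\FC_n$, and hence trivial. As $G$ is connected, $\varphi_n$ is equivariant, and the isomorphisms of perverse sheaves \eqref{integral} lift uniquely, and so associatively.
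\end{proof}

Conditions (H1) and (H2) now hold for $\CF_n=\varphi_n$. Condition (H3) follows from \S\ref{affine} and the next lemma. Local models for projective $X$ are studied in \cite{RS}; the argument here uses only the existence of a d-critical structure.

\begin{lemma}\label{local}
Fix $n$ and \'etale coordinates at $p\in X$. If $B$ is a sufficiently small coordinate ball around $p$, then $\varphi_n\cong\phi_n$ over $B^{(n)}$.
\end{lemma}
\begin{proof}
We may take $X$ affine, so that $\FM_n=Y/\GL_n$ with $Y$ the affine scheme of $n$-dimensional representations of $\BC[X]$. Let $y\in Y$ be the fixed point $\CO_p^{\oplus n}$. The coordinates identify the preimage $Y_B$ of $B^{(n)}$ with the space of commuting triples with spectrum in a ball. By triangularisation, every invariant neighbourhood of $y$ contains some $Y_B$. So we may shrink to invariant neighbourhoods of $y$ at will.

Embed $Y$ equivariantly in a smooth affine variety $U$ with $T_yU=T_yY$, and let $J$ be its ideal. Extend $Y\to\mathfrak{gl}_n^3$ equivariantly to $U$. The extension is \'etale at $y$, and $J$ is the Jacobian ideal of $W$. The d-critical structure is an invariant element of $\CO_U/J^2$, which we lift to an invariant function $f$ vanishing on $Y^{\mathrm{red}}$. Since the embedding is minimal, $J$ is also the Jacobian ideal of $f$ \cite[Prop.~2.7]{Joy}. Up to shift, the pullback of $\varphi_n$ is the sheaf of vanishing cycles $\phi_f$, twisted by a $\mu_2$-torsor \cite[Thm.~6.9]{BBDJS}. The space $Y_B$ is contractible, so it suffices to prove $\phi_f\cong\phi_W$ on $Y_B$.

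In the completion at $y$ the ideal $J$ is homogeneous, so Euler's identity gives $f,W\in J$. Set $f_t=(1-t)W+tf$. Its derivatives lie in $J$, and by Nakayama's lemma they generate $J$ at $y$ for all $t$ outside a finite set not containing $0$ or $1$. Choose a bounded simply connected domain $\Omega\subset\BC$ containing $0$ and $1$, whose closure avoids this set. Consider $F(t,v)=f_t(v)$. For small $B$, the derivatives of $F$ in the directions of $U$ generate $J$ along $\Omega\times Y_B$, and $\partial_tF\in J$. This has two consequences.

Firstly, near each point of $\Omega\times Y_B$ there is a vertical vector field $\eta$ with $(\partial_t+\eta)F=0$. Its flow makes $F$ locally independent of $t$. So the base change morphism $\phi_F|_{\{t\}\times Y_B}[-1]\to\phi_{f_t}$ is invertible.

Secondly, the critical scheme of $F$ is $\Omega\times Y_B$. The Euler characteristics of the stalks of $\phi_F$ are the values of the Behrend function of this scheme \cite[\S1.2]{Beh}, and so agree with those of $\Q_\Omega[1]\boxtimes\phi_W$. These two perverse sheaves therefore have the same characteristic cycle, and hence the same singular support. By \cite[Prop.~5.4.5]{KS}, $\phi_F$ is pulled back from $Y_B$. Now restrict to $t=0$ and $t=1$.
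\end{proof}

\subsection{Tautological classes}
The classes $u$ and $\psi$ are additive in short exact sequences. So they act on $\SA$ by commuting derivations, as in \cite[\S4]{Dav22}. Write
\[
\mm\colon H[u]^{\otimes n}=H^{\otimes n}[x_1,\dots,x_n]\to\CA_X
\]
for the product of $n$ classes of length one.

\begin{lemma}\label{taut}
The kernel of $\mm$ is stable under multiplication by $(H[u]^{\otimes n})^{\FS_n}$.
\end{lemma}
\begin{proof}
The support of $\mathcal E$ is finite over $\FM_n$. Using the Chern character with supports \cite{Iv}, we can therefore integrate $\ch(\mathcal E)\mathrm{td}(X)\lambda$ over $X$, for any $\lambda\in H$. The resulting class is additive in short exact sequences. By Riemann--Roch it equals $e^u\lambda$ on $\FM_1$. By the projection formula, $\ker\mm$ is stable under $\sum_j1\otimes\dots\otimes u^k\lambda\otimes\dots\otimes1$, where $j$ is the position of the nontrivial factor. These power sums generate the ring of invariants.
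\end{proof}

\section{Restriction to curvilinear sheaves}
In this section we work with arbitrary Hall data, and we do not assume that $H$ is free.

\subsection{Classes supported on diagonals}
For $\mathbf a=(a_1,\dots,a_r)$ with sum $n$, set
\[
\sA^j_{\mathbf a}=\Hom(i_{\mathbf a*}\Q_{X^r},\SA_n[j])=\HO^j_G(X^r,i_{\mathbf a}^!\SA_n).
\]
An element $\beta\in\sA_{\mathbf a}$ sends $\lambda\in\HO_G(X^r)$ to a class $\beta(\lambda)\in\CA_X$. Elements $\beta\in\sA_a$ and $\beta'\in\sA_b$ have a product $\beta\beta'\in\sA_{a,b}$. Identifying $\sA_{b,a}$ with $\sA_{a,b}$ by swapping the factors of $X^2$, they also have a commutator. Composing $\beta\beta'$ with the Gysin morphism of $\Delta$ gives $\beta\circ\beta'\in\sA_n$, with $(\beta\circ\beta')(\lambda)=(\beta\beta')(\Delta_*\lambda)$. There is an exact sequence
\begin{equation}\label{les}
\sA_n\xrightarrow{\ \delta\ }\sA_{a,b}\longrightarrow\HO_G(X^2\setminus\Delta,i_{a,b}^!\SA_n),
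\end{equation}
where $(\delta\beta)(\lambda\otimes\mu)=\beta(\lambda\mu)$.

The complex $i_n^!\Sym(\SG)_n$ is a sum of shifted constant sheaves, one for each monomial in the summands of $\SG$. A monomial with $r$ factors and total exponent $k$ of $u$ lies in degree
\begin{equation}\label{deg}
2k-2+(2d-2)(r-1).
\end{equation}
By (H3), $i_n^!\SA_n$ therefore lies in degrees at least $-2$, and its lowest cohomology sheaf is a rank one local system, locally generated by $\gamma$. In particular
\begin{equation}\label{low}
\sA_n^j=0\ \text{ for }j<-2,\qquad\dim\sA_n^{-2}\leq1 .
\end{equation}

By \S\ref{curv}, restriction to $\FC_n$ followed by Poincar\'e duality gives maps
\[
\rho\colon\sA_n^j\to\HO_G^{j+2}(\FP_n),\qquad\rho\colon\sA_{a,b}^j\to\HO_G^{j+4}(\FP_{a,b}).
\]
They take $\delta$ to the Gysin map of $\FP_n\subset\FP_{a,b}$. By Lemma \ref{normal} and the transversality of $\gr$,
\begin{equation}\label{rhoprod}
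\rho(\beta\beta')=\gr^*(\rho\beta\boxtimes\rho\beta').
\end{equation}

\subsection{BPS generators}
\begin{proposition}\label{alpha}
There are unique elements $\alpha_n\in\sA_n^{-2}$ with $\rho(\alpha_n)=1$. Every commutator $[u^k\alpha_a,u^l\alpha_b]$ lies in the image of $\delta$, and
\[
[\alpha_a,\alpha_b]=0,\qquad[u\alpha_a,\alpha_b]=-ab\,\delta(\alpha_{a+b}).
\]
\end{proposition}
\begin{proof}
Uniqueness follows from \eqref{low}, and $\alpha_1$ is the class $1$. Suppose that $\alpha_a$ has been constructed for all $a<n$, and let $a+b=n$.

By \eqref{fact}, $i_{a,b}^!\SA_n\cong i_a^!\SA_a\boxtimes i_b^!\SA_b$ on the connected space $X^2\setminus\Delta$. So the last term of \eqref{les} has dimension at most one in degree $-4$. Both $\alpha_a\alpha_b$ and $\alpha_b\alpha_a$ restrict to $1$ on curvilinear sheaves, by \eqref{rhoprod}. Hence they agree over $X^2\setminus\Delta$. There the universal sheaf splits into its parts at the two points, and correspondingly $u=u'+u''$. Inserting $u^k$ and $u^l$ multiplies the product by $(u')^k(u'')^l$, in either order. So all the commutators vanish over $X^2\setminus\Delta$, and lie in the image of $\delta$. In particular $[\alpha_a,\alpha_b]=0$, by \eqref{low}.

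Write $[u\alpha_a,\alpha_b]=\delta(\beta)$ with $\beta\in\sA_n^{-2}$, and let $c=\rho(\beta)\in\Q$. A curvilinear sheaf with cycle $ap+bq$ has one subsheaf and one quotient with cycle $ap$. Their sections form bundles $\mathcal V'$ and $\mathcal V''$ on $\FP_{a,b}$, and \eqref{rhoprod} gives
\[
c\,[\FP_n]=c_1(\mathcal V')-c_1(\mathcal V'').
\]
Forget the $G$-action and choose analytic coordinates at $p$. For a line $\ell$ through $p$ and a point $q\in\ell$ near $p$, consider the divisor $ap+bq$ on $\ell$. This maps a neighbourhood of the zero section of $\CO_{\BP^{d-1}}(-1)$ to $\FP_{a,b}$, transversally to $\FP_n$. So $[\FP_n]$ pulls back to $-\xi$ on $\BP^{d-1}$, where $\xi=c_1(\CO(1))\neq0$. On $\BP^{d-1}$ we have
\[
\mathcal V'=\bigoplus_{b\leq j<n}\CO(j),\qquad\mathcal V''=\bigoplus_{0\leq j<a}\CO(j),
\]
so $c=-ab$. Thus $\alpha_n=-\beta/ab$ has the required properties.
\end{proof}

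\subsection{PBW isomorphism}
The elements $u^k\alpha_n$ define a morphism $\SG\to\SA$. Taking symmetrised products gives $\Psi\colon\Sym(\SG)\to\SA$.

\begin{theorem}\label{PBW}
The morphism $\Psi$ is an isomorphism.
\end{theorem}
\begin{proof}
We may forget the $G$-action, and we use induction on $n$. Since $\oplus$ is finite, taking the direct sum of the stalks at all cycles is a symmetric monoidal functor. It takes $\Sym(\SG)$ to the polynomial ring on the stalks of the $u^k\alpha_a$ at the points of $X$. By Proposition \ref{alpha}, the images of generators at distinct points commute. So if $c=c'+c''$ with $c'$ and $c''$ disjoint, then $\Psi_c=\Psi_{c'}\otimes\Psi_{c''}$ under \eqref{fact}. Hence $\Psi_n$ is invertible away from the small diagonal.

Near a point of the small diagonal, use (H3) to regard $\Psi_n$ as an endomorphism of $\SG_n\oplus\Sym^{\geq2}(\SG)_n$. The element $\alpha_n$ is a nonzero multiple of $\gamma$, so $\Psi_n|_{\SG_n}$ is a nonzero multiple of the inclusion. It remains to consider the induced endomorphism of $\Sym^{\geq2}(\SG)_n$. Each perverse cohomology sheaf of this complex is a finite sum of summands of sheaves $i_{\mathbf a*}\Q_{X^r}[dr]$ with $r\geq2$. These have no subobject or quotient supported on the small diagonal. An endomorphism that is invertible away from the small diagonal is therefore invertible.
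\end{proof}

In particular, $\sA_n$ is a free $H$-module with a basis indexed by monomials in the $u^k\alpha_a$, in the degrees \eqref{deg}.

\subsection{The quadratic relation}
The product $\mm$ extends to $\HO_G(X^2)[x_1,x_2]$. Set $t=x_1-x_2$ and $\bar\sigma_2=\frac12(\sigma_2\otimes1+1\otimes\sigma_2)$.

\begin{proposition}\label{quad}
We have $\mm(t^3+\bar\sigma_2t+\sigma_3)=0$.
\end{proposition}
\begin{proof}
The map $\ev\colon\FC_{1,1}\to\FC_2$ is the base change of the double cover $\mathrm{Bl}_\Delta(X^2)\to\Hilb_2(X)$. Let $\iota$ be its involution, and let $j\colon E\to\FC_{1,1}$ be the preimage of the exceptional divisor $\BP(T_X)$. Then $E\cong\FP_2$ and $j^*[E]=-\xi$, where $\xi=c_1(\CO(1))$. By the excess intersection formula, the class of the diagonal pulls back, as a class with supports in $E$, to
\[
\varepsilon=c_{d-1}(T_X/\CO(-1))=\xi^{d-1}+c_1\xi^{d-2}+\dots+c_{d-1}.
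\]

We first show that restriction from $\FM_2$ to $\FC_2$ is injective in degree two. By Theorem \ref{PBW}, $\sA_2$ is spanned over $H$ in degrees at most two by elements $u^k\alpha_2$ and $u^k(\alpha_1\circ\alpha_1)$. Their images under $\rho$ are $u^k$ and $u^k\varepsilon$. These are independent over $H$, as one sees by pulling back along $\BP(T_X)\times\mathrm B\BC^*\to\FP_2$. So $\rho$ is injective on $\sA_2^2$, which is the cohomology with supports over the diagonal of $X^{(2)}$. Away from the diagonal, $\FM_2=\FC_2$. The claim follows from the four lemma.

Set $h=t^3+\bar\sigma_2t+\sigma_3$, so that $\mm(h)$ has degree two. Since $\ev^*$ is injective, it now suffices to show that $\ev^*\ev_*h=h+\iota^*h$ vanishes on $\FC_{1,1}$. A point of $\FC_{1,1}$ is a line bundle $F$ on a length two subscheme with ordered support $(p_1,p_2)$. The quotient is $F|_{p_2}$, and the subsheaf is $F|_{p_1}\otimes\CO(-E)$. Hence $t=y-[E]$, where $y=\iota^*x_2-x_2$. We have $\iota^*y=-y$, and $y[E]=0$ because $\iota$ is the identity on $E$. So
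\[
\tfrac12(h+\iota^*h)=-[E]^3-\bar\sigma_2[E]+\sigma_3=j_*(-\xi^2-\sigma_2+\kappa\varepsilon).
\]
If $d=3$ then $c_1=0$ and $\kappa\varepsilon=\xi^2+c_2$, so this vanishes. If $d=2$, the class in brackets is $-(\xi^2+c_1\xi+c_2)$, which is zero on $\BP(T_X)$.
\end{proof}

\section{Proofs of main results}
We write $e_i(\lambda)=u^i\alpha_1(\lambda)\in\CA_X$, and $e_i=e_i(1)$. Proposition \ref{alpha} gives $[e_0,e_0(\mu)]=0$ and $[e_0,[e_0,e_1]]=[\alpha_1(1),\alpha_2(1)]=0$. In other words,
\begin{equation}\label{seeds}
\mm(1\otimes\mu-\mu\otimes1)=0,\qquad\mm(x_1-2x_2+x_3)=0 .
\end{equation}

\begin{theorem}\label{main}
If $H$ is free over $R$, the elements $e_i(\lambda)$ define an isomorphism $\CY_X^+\to\CA_X$.
\end{theorem}
\begin{proof}
We apply Lemma \ref{taut}. Multiplying the first relation of \eqref{seeds} by the symmetrisation of $x_1^ix_2^j(\lambda\otimes1)$ gives \eqref{Y1}. Multiplying the relation of Proposition \ref{quad} by the same element, and using \eqref{Y1} to move $\sigma_2$ to the first slot, gives \eqref{Y2}. Multiplying the second relation of \eqref{seeds} by the symmetrisation of $x_1^{i_1}x_2^{i_2}x_3^{i_3}(\lambda_1\otimes\lambda_2\otimes\lambda_3)$ gives \eqref{Y3}. So the homomorphism exists.

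Its image is stable under the derivation $u$, and contains every $\alpha_n(\lambda)$, since $[e_1,\alpha_{n}(\lambda)]=-n\alpha_{n+1}(\lambda)$. Theorem \ref{PBW} and the K\"unneth formula show that symmetrised products of the $u^k\alpha_n(\lambda)$ give an isomorphism $\Sym_R(\fg_X)\cong\CA_X$. So the homomorphism is surjective, and by Proposition \ref{bound} it is injective.
\end{proof}

\begin{corollary}\label{envelope}
Let $H$ be free over $R$. Then $\fg_X$ is closed under the commutator if and only if $\sigma_3=0$, in which case $\fg_X\cong\fw_X$ and $\CA_X\cong\UEA_R(\fw_X)$.
\end{corollary}
\begin{proof}
If $\fg_X$ is closed, then $(e_0e_0)(\sigma_3)\in\fg_X$ by \eqref{Y2}. This element is the image of the symmetric tensor $\sigma_3\in\Sym^2_R(\fg_X)$, so $\sigma_3=0$ by Theorem \ref{PBW}.

If $\sigma_3=0$, the surjection $\CA_X\cong\CY_X^+\to\UEA_R(\fw_X)$ of Lemma \ref{wlem} is an isomorphism, since the graded dimensions agree. It identifies $\fw_X$ with the Lie algebra generated by the $e_i(\lambda)$. This contains $\fg_X$, by the argument of Theorem \ref{main}, and has the same graded dimensions.
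\end{proof}

We now drop the freeness assumption. Define
\[
\langle a,b\rangle=\kappa\,\alpha_a\circ\alpha_b-\sigma_2\alpha_{a+b},\qquad
\theta_n=\psi\alpha_n-\frac1nu^2\alpha_n-\frac12\sum_{a+b=n}ab\,\langle a,b\rangle\ \in\sA_n^2 .
\]
Since $\sum_{a+b=n}ab=(n^3-n)/6$, the sheaf-level form of \eqref{R2} is the equation $\theta_n=0$.

\begin{lemma}\label{global}
For arbitrary Hall data, $\theta_n(1)=0$.
\end{lemma}
\begin{proof}
In this proof every element of $\sA_n$ is evaluated at $1$. Set
\[
L_n=u\alpha_n/n,\qquad M_n=u^2\alpha_n/n^2,\qquad K_n=\psi\alpha_n/n-M_n .
\]
We must show that $K_n=\frac1{2n}\sum ab\langle a,b\rangle$. By Proposition \ref{alpha} and the Leibniz rule, $\langle a,b\rangle$ is symmetric in $a,b$ and commutes with $\alpha_c$, and
\[
[L_a,\alpha_b]=-b\alpha_{a+b},\qquad[L_c,\langle a,b\rangle]=-a\langle a+c,b\rangle-b\langle a,b+c\rangle .
\]
Clearly $K_1=0$. Since $\alpha_2=-\mm(t)$, Proposition \ref{quad} gives $4K_2=-\mm(t^3)=\langle1,1\rangle$. Let $n\geq3$, assume the result in lengths less than $n$, and let $a+b=k\leq n$.

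Applying $\psi$ to $[\alpha_a,\alpha_b]=0$, and $u$ to $[L_a,\alpha_b]=-b\alpha_k$, gives
\[
a[M_a,\alpha_b]=b[M_b,\alpha_a],\qquad a[M_a,\alpha_b]+b[L_a,L_b]=-bkL_k .
\]
Together with the same equations for $(b,a)$, these yield
\[
[L_a,L_b]=(a-b)L_k,\qquad[M_a,\alpha_b]=-2bL_k .
\]
Set $\epsilon_{a,b}=[L_a,M_b]-(2a-b)M_k$. Applying $u$ to the formula for $[L_a,L_b]$ gives $b\epsilon_{a,b}=a\epsilon_{b,a}$. Next, $\psi L_a=u(M_a+K_a)$, so
\[
[\psi L_a,\alpha_b]=u[M_a+K_a,\alpha_b]-b[M_a+K_a,L_b]=-2bkM_k+b[L_b,M_a+K_a].
\]
Applying $\psi$ to $[L_a,\alpha_b]=-b\alpha_k$ therefore gives $\epsilon_{a,b}+\epsilon_{b,a}=-S_{a,b}$, where $S_{a,b}=[L_a,K_b]+[L_b,K_a]+kK_k$. Hence
\begin{equation}\label{LM}
[L_a,M_b]=(2a-b)M_k-\frac akS_{a,b}.
\end{equation}

For $n=3$, Lemma \ref{taut} and \eqref{seeds} give $[L_1,[L_1,M_1]]=[e_1,[e_1,e_2]]=0$. By \eqref{LM} this says that $K_3=-\frac43[L_1,K_2]=\frac23\langle1,2\rangle$, as required.

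For $n=m+2\geq4$, substitute \eqref{LM} in the Jacobi identity for $L_1,L_m,M_1$. The result is
\begin{equation}\label{jac}
\frac m{n-1}[L_1,S_{1,m}]+\frac{n^2-2n-2}nS_{1,n-1}=[L_m,K_2]+\frac mnS_{2,m}.
\end{equation}
In the difference of the two sides, $K_n$ has coefficient $n(n-3)\neq0$. So it suffices to check that the claimed value of $K_n$ satisfies \eqref{jac}.

Represent $\frac12\sum_{a+b=k}h(a,b)\langle a,b\rangle$ by the symmetric function $h$. Then $K_k$ is $ab/k$, and $[L_c,-]$ sends $h$ to $-(a-c)_+h(a-c,b)-(b-c)_+h(a,b-c)$, where $x_+=\max(x,0)$. Let $\chi$ be $1$ if $\min(a,b)=1$ and $0$ otherwise. We find
\begin{align*}
S_{1,k-1}&=\frac{3ab-k}{k-1},&[L_1,S_{1,m}]&=\frac{(n-1)(n-2)-3n-3(n-4)ab}m,\\
[L_m,K_2]&=-\frac\chi2,&S_{2,m}&=\frac{6ab-4n}m+\frac{n\chi}{2m}.
\end{align*}
Both sides of \eqref{jac} equal $6ab/n-4$.
\end{proof}

\begin{theorem}\label{cutjoin}
For every surface and every Calabi--Yau threefold, $\theta_n=0$ in $\sA_n$.
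\end{theorem}
\begin{proof}
By Theorem \ref{PBW}, the map $\sA_n\to\CA_X$ sending $\beta$ to $\beta(1)$ is a direct sum over monomials. For a monomial with $r$ factors, it is the Gysin map $H\to\HO_G(X^r)$ of the small diagonal. So Lemma \ref{global} proves the theorem whenever these Gysin maps are injective. This is the case if $X$ is projective, and if $(X,G)=(\BA^3,\mathrm{SL}_3)$.

A surface has a smooth projective equivariant compactification, by \cite{Sum} and equivariant resolution of singularities. The element $\theta_n$ is restricted from the compactification, and so vanishes.

Let $X$ be a threefold. The coefficients in $\theta_n$ of the monomials with one factor vanish, by the first paragraph. By \eqref{deg}, $\theta_n$ is then a linear combination of the elements $\alpha_a\circ\alpha_b$ with coefficients in $H^0=\Q$. These coefficients can be computed after forgetting $G$ and restricting to a ball $B$.

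Choose $B$ so that Lemma \ref{local} applies in all lengths up to $n$. For $a+b\leq n$, the isomorphism \eqref{integral} becomes an isomorphism
\[
\phi_a\boxtimes\phi_b\cong\gr_*\ev^!\phi_{a+b}\qquad\text{over }B^{(a)}\times B^{(b)}.
\]
We do not need to know that it is the standard one. Both sides are defined on all of $\FM_a(\BA^3)\times\FM_b(\BA^3)$, and are $\mathrm{SL}_3$-equivariant. As $W$ is homogeneous, both are conic for the dilation action of $\mathbb R_{>0}$. Each orbit of this action meets the open set over $B^{(a)}\times B^{(b)}$ in a nonempty interval. So the isomorphisms extend uniquely \cite[\S3.7]{KS}, and remain associative. Being isomorphisms of perverse sheaves, they are automatically $\mathrm{SL}_3$-equivariant.

We obtain Hall data for $(\BA^3,\mathrm{SL}_3)$ in lengths up to $n$, agreeing over $B$ with those of $X$. Our arguments in length $n$ use no greater length, so $\theta_n=0$ for these data by the first paragraph. The elements $\alpha_a$ for the two sets of data agree over $B$, since they are characterised there by $\rho(\alpha_a)=1$. Hence the remaining coefficients vanish.
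\end{proof}

This completes the proof of Theorem \ref{ThmC}.

\begin{theorem}\label{supports}
If $I$ is free over $R$, then $\CA_{X,I}$ has the presentation stated in Theorem \ref{ThmD}. It is supercommutative if and only if the cup product on $I$ is zero.
\end{theorem}
\begin{proof}
Cohomology with the given supports is a lax symmetric monoidal functor, which takes $i_{\mathbf a*}\Q_{X^r}$ to $I^{\otimes r}$. Applying it to Theorem \ref{ThmC}, we see that \eqref{R1} and \eqref{R2} hold in $\CA_{X,I}$. We also see that, if $\mathcal B$ is the algebra defined by the presentation, the composition
\[
\Sym_R\Big(\bigoplus_{n\geq1}I[u][2]\Big)\longrightarrow\mathcal B\longrightarrow\CA_{X,I}
\]
is an isomorphism. Here the first map takes symmetrised products. It remains to prove that it is surjective.

By \eqref{R2}, the subalgebra generated by the elements $u^k\alpha_n(\lambda)$ is stable under $\psi$, so it is all of $\mathcal B$. Filter $\mathcal B$ by giving $u^k\alpha_n(\lambda)$ weight $k$. Then $u$ and $\psi$ induce derivations of $\Gr\mathcal B$, of weights one and two. The latter sends $u^k\alpha_n(\lambda)$ to $u^{k+2}\alpha_n(\lambda)/n$. Fix $a,b,\lambda,\mu$, and consider the linear map
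\[
\Q[x,y]\to\Gr\mathcal B,\qquad x^ky^l\mapsto[u^k\alpha_a(\lambda),u^l\alpha_b(\mu)].
\]
By \eqref{R1}, its kernel contains $1$ and $x$. The two derivations show that the kernel is stable under multiplication by $x+y$ and $x^2/a+y^2/b$. The quotient of $\Q[x,y]$ by these two polynomials has basis $1,x$, so the kernel is everything. Thus $\Gr\mathcal B$ is supercommutative, and surjectivity follows.

Finally, by Proposition \ref{alpha}, every commutator $[u^k\alpha_a(\lambda),u^l\alpha_b(\mu)]$ is a linear function of $\lambda\mu$. For $(k,l)=(1,0)$ this function is injective. This proves the last statement.
\end{proof}

For $X=\BA^2$ and $G$ trivial, the last statement recovers the commutativity theorems of \cite{Hen}.

\begin{remark}\label{sharp}
Neither the freeness of $H$ nor the normalisation of the orientation can be dropped from Theorem \ref{ThmA}. Let $G=\BC^*$ act by translation on $X=\BC^*\times\BA^{d-1}$. Then $H=\Q$, while $\HO_G(X^2)=\HO(\BC^*)$. By Theorem \ref{PBW} there are odd classes in length two, but none in length one.

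Next, let $X$ be an abelian threefold, with $G$ trivial. Twist the orientations by the symmetric powers of a nontrivial local system $\SL$ of order two. The length one part becomes $\HO(X,\SL)[u][2]=0$. By Theorem \ref{PBW} and the projection formula, the length two part still contains a copy of $\HO(X,\SL^{\otimes2})\neq0$.

The failure of spherical generation for nilpotent supports is shown in \cite[\S5]{Dav22}.
\end{remark}

\end{document}
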